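\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
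\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Krylov's estimate for kinetic It\^o processes\\ with an exponent independent of ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Krylov's estimate, with its determinant weight, for kinetic It\^o processes whose
diffusion matrix need be neither bounded nor elliptic. The Lebesgue exponent depends only on the
dimension $d$ of the velocity. It follows that the kinetic Aleksandrov maximum principle holds with
a single exponent for all ellipticity ratios. We also disprove the conjecture that the best such
exponent is $4d$: it is at least $4d+1$, and it is strictly larger than $6$ when $d=1$.
\end{abstract}

\section{Introduction}
We study It\^o processes in the phase space $\R^{2d}$ of the form
\begin{equation}\label{eq:sde}
  \begin{cases}
    dX_t=V_t\,dt,\\
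    dV_t=b_t\,dt+\sigma_t\,dW_t,
  \end{cases}
  \qquad a_t:=\tfrac12\sigma_t\sigma_t^{*},
\end{equation}
where $W$ is a Brownian motion and $b,\sigma$ are progressively measurable. Every solution of a
Langevin equation is of this form, whether its coefficients depend on the state, on a control or,
as in the McKean-Vlasov (MKV) case, on the law of the solution.

The basic tool for stochastic equations with measurable coefficients is Krylov's estimate
\cite{Kr80,Kr86}. For the velocity alone it reads
\begin{equation}\label{eq:classical}
  \EE\left[\int_0^\tau(\det a_t)^{\frac1{d+1}}f(t,V_t)\,dt\right]\le C\|f\|_{L^{d+1}},
\end{equation}
where $\tau$ is a stopping time and $C$ depends only on $d$ and on a bound for
$\EE\int_0^\tau(\tr a_t+|b_t|)dt$. No ellipticity is assumed, and the exponent depends only on the
dimension. Veretennikov \cite{Ver} and Pascucci, Rondelli and Veretennikov \cite{PRV} construct weak
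solutions of degenerate MKV equations by applying such bounds to the non-degenerate component. Since
\eqref{eq:classical} gives no information on the position, they require continuity in that variable.

Estimates for the pair $(X,V)$, or in analytic terms Aleksandrov maximum principles for
\begin{equation}\label{eq:L}
  \cL=\p_t+v\cdot\nabla_x+a(t,x,v):\nabla_v^2,
\end{equation}
have been obtained only recently for measurable coefficients, and only under the condition
\begin{equation}\label{eq:ell}
  \kappa^{-1}I\le a\le\kappa I.
\end{equation}
The known results are of two kinds:
\begin{itemize}
\item for general coefficients, an $L^p$ estimate is proved by Hao and Zhang \cite{HZ} and in the note
\cite{six} of Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu. These works settle the kinetic
Krylov-Safonov problem, for which partial results are found in \cite{AT,Zhu}. Their exponent
$p=p(d,\kappa)$ tends to infinity with $\kappa$ (see the discussion in \cite{LMM}, Sect.~1.3);
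\item exponents independent of $\kappa$ are obtained by Loher, Mooney and Mouhot \cite{LMM} for special
coefficients: any $p>2d+1$ if $a=a(t,v)$, and any $p>4$ if $d=1$ and $a=a(x,v)$. For $a=a(t,x)$ the
range $p>2d+1$ follows from the divergence form theory.
\end{itemize}
Conjecture 1.3(c) of \cite{LMM} predicts that for general coefficients the critical exponent stays
bounded as $\kappa\to\infty$, and that its limit is $4d$. We prove the first prediction and disprove
the second. Our main result is a kinetic version of \eqref{eq:classical} which does not use
\eqref{eq:ell} at all.

\begin{theorem}[\bf Krylov's estimate]\label{t:K}
There exist $p\in(1,\infty)$ and $C>0$, depending only on $d$, with the following property. Let $(X,V)$
be as in \eqref{eq:sde}, let $\tau$ be a stopping time, and let $T,L>0$ be such that
$$\EE[\tau]\le T,\qquad \EE\int_0^\tau\tr a_t\,dt\le L^2,\qquad \EE\int_0^\tau|b_t|\,dt\le L.$$
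Then, for every Borel function $f\ge0$,
\begin{equation}\label{eq:K}
  \EE\left[\int_0^\tau(\det a_t)^{\frac1{d+1}}f(t,X_t,V_t)\,dt\right]\le
  C\,\frac{(TL^{2d})^{\frac1{d+1}}}{(T^{d+1}L^{2d})^{\frac1p}}\,\|f\|_{L^p(\R^{1+2d})}.
\end{equation}
\end{theorem}

\begin{remark}
The MKV-Langevin equation of \cite{PRV} has a diffusion coefficient which is bounded from below but
may grow linearly, so that \eqref{eq:ell} fails. Theorem \ref{t:K} applies to any solution with
bounded second moments on $[0,T]$. It shows that the measure $dt\,\PP((X_t,V_t)\in\cdot)$ has a
density in $L^{p/(p-1)}([0,T]\times\R^{2d})$, without any continuity of the coefficients.
\end{remark}

To state the analytic counterpart, let $\cO=\{0<t<1,\ |x|<1,\ |v|<1\}$ and
$$\p_k\cO=\overline\cO\cap\big(\{t=1\}\cup\{|v|=1\}\cup\{|x|=1,\ x\cdot v\ge0\}\big).$$
The reflection $(t,x)\mapsto(-t,-x)$ turns this setting into that of \cite{LMM}.

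\begin{theorem}[\bf Maximum principle]\label{t:A}
Let $p$ be as in Theorem \ref{t:K} and let $a$ be any measurable field of positive definite symmetric
matrices on $\cO$. Let $u\in C(\overline\cO)$ be such that $\p_tu,\nabla_xu,\nabla_vu,\nabla_v^2u$ are
continuous in $\cO$. If $\cL u\ge-f$ a.e., with $f\ge0$, then
$$\sup_\cO u\le\sup_{\p_k\cO}u+C\big\|(\det a)^{-\frac1{d+1}}f\big\|_{L^p(\cO)},$$
where $C$ depends only on $d$.
\end{theorem}

\begin{definition}[\bf Critical exponent]
Given $p>1$ and $\kappa\ge1$, we say that $(\mathrm A_{p,\kappa})$ holds if there is a constant $C$ such that
$$\sup_\cO u\le\sup_{\p_k\cO}u_++C\|(\cL u)_-\|_{L^p(\cO)}$$
for all smooth $u$ and all smooth $a$ satisfying \eqref{eq:ell}. We denote by $p_*(d)$ the infimum of
those $p$ for which $(\mathrm A_{p,\kappa})$ holds for every $\kappa$.
\end{definition}

The conjecture in \cite{LMM} says that $p_*(d)=4d$, and the inequality $p_*(d)\ge4d$ is recorded there.

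\begin{theorem}[\bf Critical exponent]\label{t:low}
For every $d\ge1$ we have $4d+1\le p_*(d)<\infty$. Moreover $p_*(1)>6$.
\end{theorem}

Thus for $d=1$ even the homogeneous dimension $4d+2$ of space-time is not an admissible exponent. We
do not determine $p_*(d)$. The exponent in Theorem \ref{t:K} comes from an argument by contradiction
and is not explicit.

\medskip
Theorems \ref{t:K} and \ref{t:A} follow from an inequality for the Fokker-Planck equation. Its proof
uses only the symmetries of the equation, so we state it under the following hypothesis.

\begin{assumption}[\bf Structural assumptions]\label{H}
$\GG$ is a homogeneous Lie group, with law $\circ$ and dilations $\delta_r$, such that:
\begin{itemize}
\item[i)] its Lie algebra is generated by linearly independent left-invariant vector fields
$D=(D_1,\dots,D_d)$ and $Y$, which are homogeneous of degree one and two respectively;
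\item[ii)] for every positive definite symmetric $d\times d$ matrix $A$ there is an automorphism $\theta_A$ of
$\GG$ such that $Y(f\circ\theta_A)=(Yf)\circ\theta_A$ and $D(f\circ\theta_A)=A^{1/2}(Df)\circ\theta_A$
for all smooth $f$.
\end{itemize}
\end{assumption}
The case relevant to \eqref{eq:sde} is the Galilean group $\R^{1+2d}$, with $D=\nabla_v$,
$Y=\p_t+v\cdot\nabla_x$ and
\begin{gather*}
  (t,x,v)\circ(s,y,v')=(t+s,\,x+y+sv,\,v+v'),\\
  \delta_r(t,x,v)=(r^2t,r^3x,rv),\qquad \theta_A(t,x,v)=(t,A^{1/2}x,A^{1/2}v).
\end{gather*}
Other examples are the groups of Kolmogorov chains $(V,\int V,\iint V,\dots)$ of any length, and the
product of $\R$ with a free Carnot group, such as the first Heisenberg group.

\begin{definition}[\bf System]
A \emph{system} is a quadruple $U=(m,w,j,g)$ of smooth integrable functions on $\GG$, where $m\ge0$,
$w$ is a positive semi-definite symmetric $d\times d$ matrix, $j$ is $\R^d$-valued, $g$ is real-valued, and
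\begin{equation}\label{eq:sys}
  Ym-D^2:w=D\cdot j+g,\qquad D^2:w:=\sum_{i,l=1}^dD_iD_lw_{il}.
\end{equation}
We set $|U|=m+\tr w+|j|+|g|$, $\|U\|_1=\int_\GG|U|$ and
$$\Phi(U)=\Phi(m,w):=(m\det w)^{\frac1{d+1}}.$$
\end{definition}
On the cone $\{m\ge0,\,w\ge0\}$ the function $\Phi$ is continuous, monotone, concave and homogeneous of
degree one, and $\Phi(U)\le|U|$.

\begin{theorem}[\bf Integrability]\label{t:I}
Under Assumption \ref{H}, there exist $q>1$ and $C>0$, depending only on $\GG$, $D$ and $Y$, such that
$\|\Phi(U)\|_{L^q(\GG)}\le C\|U\|_1$ for every system $U$.
\end{theorem}

The proof has two parts. First, we show that at a suitable level of concentration of $U$, the
average of $(m,w)$ is almost degenerate on most of the corresponding Calder\'on-Zygmund balls. Second,
on such a ball one of the automorphisms $\theta_A$ reduces the mass of $U$ by a large factor and leaves
$\Phi(U)$ unchanged. Repeating the two steps gives a power decay for the distribution of $\Phi(U)$.

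\begin{remark}
Theorem \ref{t:I} is a non-commutative analogue of Serre's compensated integrability \cite{Serre}.
Several of its ingredients are borrowed. Lemma \ref{l:rig} combines a weak $L^1$ bound with positivity
in the manner of Allard \cite{All} and of De Philippis and Rindler \cite{DPR}; related Euclidean estimates
are in \cite{ADHRS,GRS}. The observation that the averages of a bounded coefficient have a finite total
variance across scales is central in \cite{HZ}, and it appears here as \eqref{eq:budget}. Repeated
affine normalization is familiar from the Monge-Amp\`ere equation \cite{Caf}. The envelope used in
Lemma \ref{l:amp} is a standard device of convex integration (cf. \cite{AFS} for its use in $L^p$ counterexamples).
\end{remark}

Section \ref{s:I} contains the proof of Theorem \ref{t:I}. Theorems \ref{t:K} and \ref{t:A} are deduced in
Section \ref{s:K}, and Theorem \ref{t:low} is proved in Section \ref{s:low}. The letters $c,C$ stand for
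positive constants whose values are allowed to change.

\section{Integrability: proof of Theorem \ref{t:I}}\label{s:I}

\begin{notation}
We fix a left-invariant distance $\varrho$ on $\GG$, homogeneous of degree one (see \cite{HS}). We write
$B(z,r)$ for open balls, $B_r$ if the center is the identity, and $sB$ for the concentric dilate of a
ball $B$. The Haar measure satisfies $|B(z,r)|=r^Q|B_1|$, where $Q\ge3$ is the homogeneous
dimension. We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. To a system $U$ we
associate the finite measure $\mu(dz)=|U(z)|\,dz$.
\end{notation}
We estimate the non-increasing function
$$\omega(\Lambda):=\sup\bigg\{\int_{\{\Phi(U)>\Lambda\}}\Phi(U)\ \Big|\ U\text{ is a system, }\|U\|_1\le1\bigg\}\le1,
\qquad\Lambda>0.$$
By homogeneity, for any system and any $K\ge\|U\|_1$, $K>0$, we have
\begin{equation}\label{eq:hom}
  \int_{\{\Phi(U)>\Lambda\}}\Phi(U)\le\|U\|_1\,\omega(\Lambda/K).
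\end{equation}

\subsection{Step 1: localization and change of frame}
If $U$ is a system then, by the Leibniz rule and the symmetry of $w$, so is
\begin{equation}\label{eq:loc}
  U_\chi:=\big(\chi m,\ \chi w,\ \chi j-2wD\chi,\ \chi g+mY\chi+w:D^2\chi-j\cdot D\chi\big).
\end{equation}
We have $U_\chi=U$ on $B_1$ and $\|U_\chi\|_1\le C\int_{B_2}|U|$.

Next, let $A$ be positive definite, $c_A=(\det A)^{\frac1{d+1}}$, and let $T$ be the map $z\mapsto z_0\circ\delta_r\theta_Az$.
By Assumption \ref{H},
\begin{equation}\label{eq:frame}
  U^T(z):=c_A\big(m,\ A^{-1/2}wA^{-1/2},\ rA^{-1/2}j,\ r^2g\big)(Tz)
\end{equation}
is a system, and $\Phi(U^T)(z)=\Phi(U)(Tz)$. The contribution of the first two components to $|U^T|$ is
given by the linear function
$$N_A(m,w):=c_A\big(m+\tr(A^{-1}w)\big).$$
If $m>0$ and $w>0$, the choice $A=w/m$ gives $N_A(m,w)=(d+1)\Phi(m,w)$. Since $N_A$ is monotone and $\Phi$
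is continuous, it follows that
\begin{equation}\label{eq:inf}
  \inf_AN_A(m,w)\le(d+1)\Phi(m,w),\qquad m\ge0,\ w\ge0.
\end{equation}

\begin{lemma}\label{l:frame}
There is a constant $C_1$ with the following property. For every positive definite $A$ and
$\e\in(0,1)$ there is $K=K(A,\e)\ge1$ such that, if $U$ is a system and $B$ is a ball of radius $r\le1$ with
$\mu(2B)\le\lambda|2B|$, then
$$\int_{B\cap\{\Phi(U)>\Lambda\}}\Phi(U)\le C_1\,\omega\Big(\frac{\Lambda}{K\lambda}\Big)
\int_{2B}\big(N_A(m,w)+\e|U|\big),\qquad\Lambda>0.$$
\end{lemma}
It is essential for what follows that $C_1$ depends neither on $A$ nor on $\e$.
\begin{proof}
Choose $s=s(A,\e)\in(0,1]$ such that $\delta_s\theta_A(B_2)\subseteq B_1$, $c_As\|A^{-1/2}\|\le\e$ and
$c_As^2\le\e$. The automorphism $\Theta=\delta_{sr}\theta_A$ has constant Jacobian $J=c(A,\e)r^Q$. Take a
maximal family of points $z_i\in B$ such that the points $\Theta^{-1}z_i$ are at mutual distance at least
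one, and put $T_iz=z_i\circ\Theta z$. Since $T_i(B_\rho)=\Theta(B(\Theta^{-1}z_i,\rho))$, the sets $T_i(B_1)$
cover $B$ and no point belongs to more than $5^Q$ of the sets $T_i(B_2)$. Moreover
$T_i(B_2)\subseteq B(z_i,r)\subseteq2B$.

By \eqref{eq:loc}, \eqref{eq:frame} and the choice of $s$, the systems $U_i:=(U^{T_i})_\chi$ satisfy
$$J\|U_i\|_1\le C\int_{T_i(B_2)}\big(N_A(m,w)+\e|U|\big),$$
where $C$ depends only on $\chi$. In particular $\|U_i\|_1\le K\lambda$ for some $K=K(A,\e)$. By \eqref{eq:hom},
$$\int_{T_i(B_1)\cap\{\Phi(U)>\Lambda\}}\Phi(U)\le J\int_{\{\Phi(U_i)>\Lambda\}}\Phi(U_i)
\le J\|U_i\|_1\,\omega\Big(\frac\Lambda{K\lambda}\Big).$$
Summing over $i$ proves the lemma.
\end{proof}

\subsection{Step 2: rigidity}
The next lemma says that a system cannot concentrate on small sets if, on average over each of them,
$w/m$ is close to a fixed positive definite matrix.

\begin{lemma}\label{l:rig}
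Let $A$ be positive definite and let $U_n=(m_n,w_n,j_n,g_n)$ be systems with $\sup_n\int_{B_3}|U_n|<\infty$.
For each $n$, let $\cS_n$ be a countable family of disjoint Borel subsets of $B_3$ of positive measure. Suppose that
\begin{equation}\label{eq:rig}
  \sum_{S\in\cS_n}(\diam S)^Q\to0,\qquad
  \int_{B_2\setminus\bigcup\cS_n}(m_n+\tr w_n)\to0,\qquad
  \sum_{S\in\cS_n}\Big|\int_S(w_n-m_nA)\Big|\to0.
\end{equation}
Then $\int_{B_1}m_n\to0$.
\end{lemma}
The proof is given in Section \ref{s:rig}.

\subsection{Step 3: concentration forces degeneracy}
Let $U$ be a system with $\|U\|_1\le1$ and let $\lambda\ge\lambda_0:=10^Q/|B_1|$. We call a ball $B$
\emph{$\lambda$-critical} if
\begin{equation}\label{eq:crit}
  \mu(B)=\lambda|B|\qquad\text{and}\qquad\mu(sB)\le\lambda|sB|=s^Q\mu(B)\quad\text{for all }s\ge1.
\end{equation}
Such a ball has radius at most $1/10$. Every point $z$ with $|U(z)|>\lambda$ is the center of a
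$\lambda$-critical ball: take the largest $r$ for which $\mu(B(z,r))=\lambda|B(z,r)|$. We call a ball $B$
\emph{$\e$-elliptic} if
$$\Phi\Big(\int_{10B}m,\int_{10B}w\Big)>\e\,\mu(10B).$$

\begin{proposition}\label{p:level}
For every $\e>0$ there is $M_\e\ge\lambda_0$ with the following property. For every system with
$\|U\|_1\le1$ there is $\lambda\in[\lambda_0,M_\e]$ such that the union $E_\lambda$ of all balls that are
both $\lambda$-critical and $\e$-elliptic satisfies $\lambda|E_\lambda|\le\e$.
\end{proposition}

\begin{proof}
We use the adjacent dyadic systems of Hyt\"onen and Kairema (\cite{HK}, Theor.~4.1), which exist in any
doubling metric space. There are $\vartheta\in(0,1)$ and finitely many families
$\mathcal D^\alpha=\bigcup_{l\in\mathbb Z}\mathcal D^\alpha_l$ of Borel sets, called cubes, such that:
\begin{itemize}
\item[a)] each $\mathcal D_l^\alpha$ is a countable partition of $\GG$, and $\mathcal D_{l+1}^\alpha$ refines
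$\mathcal D_l^\alpha$;
\item[b)] each cube of $\mathcal D_l^\alpha$ contains a ball of radius $c\vartheta^l$ and has diameter at most $C\vartheta^l$;
\item[c)] each ball of radius $r$ is contained in a cube, of one of the families, of diameter at most $Cr$.
\end{itemize}

\medskip\noindent{\bf Step I: a summable defect.}\\
For $R>1$ to be chosen, set $\lambda_k=R^k\lambda_0$ and
$$\Omega_k:=\Big\{z\in\GG\ \Big|\ \sup_{r>0}\frac{\mu(B(z,r))}{|B(z,r)|}>\lambda_k\Big\},\qquad k\ge0.$$
These sets are open and decreasing, and they have finite measure by the maximal inequality. Hence, for each
$\alpha$, $\Omega_k$ is the disjoint union of the maximal cubes of $\mathcal D^\alpha$ that it contains. Let
$\mathcal F_k^\alpha$ be the $\sigma$-algebra of the Borel sets that split none of these maximal cubes. It
increases with $k$.

Put $P=(m,w)/|U|$, so that $|P|\le1$ $\mu$-a.e., and let $P_k^\alpha$ be the conditional expectation of $P$ given
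$\mathcal F_k^\alpha$, with respect to $\mu$. On a maximal cube $S$ of $\Omega_k$ with $\mu(S)>0$ it equals
$\mu(S)^{-1}\int_S(m,w)$. Define
$$e_k:=\one_{\Omega_{k-1}\setminus\Omega_{k+1}}+\sum_\alpha|P_{k+1}^\alpha-P_{k-1}^\alpha|^2,\qquad k\ge1.$$
By the orthogonality of martingale increments,
\begin{equation}\label{eq:budget}
  \sum_{k\ge1}\int e_k\,d\mu\le C_2,
\end{equation}
where $C_2$ depends only on the number of dyadic families.

\medskip\noindent{\bf Step II: elliptic balls carry a defect.}\\
We claim that there are $R>1$ and $\eta>0$, depending on $\e$ but not on $U$ or $k\ge1$, such that
\begin{equation}\label{eq:defect}
  \int_{30B}e_k\,d\mu\ge\eta\,\mu(B)
\end{equation}
for every $\lambda_k$-critical and $\e$-elliptic ball $B$. Suppose not. Then for every $n\ge2$ there are $U$, $k$
and $B=B(z_0,r)$ violating \eqref{eq:defect} with $R=n$ and $\eta=1/n$. We mostly omit the index $n$, which is
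assumed to be large.

By c), $30B$ is contained in a cube $S_0\in\mathcal D^\alpha$ of diameter at most $Cr$. At every point of $S_0$ the
maximal function of $\mu$ is at least $c\lambda_k>\lambda_{k-1}$. Therefore
\begin{equation}\label{eq:inside}
  30B\subseteq S_0\subseteq\Omega_{k-1},
\end{equation}
and $P_{k-1}^\alpha$ is equal to a constant $\bar P_n$ on $30B$.

A ball with center in $30B$ and radius $s\ge r$ is contained in $B(z_0,31s)$. By \eqref{eq:crit}, the average of
$|U|$ over it is at most $31^Q\lambda_k<\lambda_{k+1}$. So only balls contained in $31B$ matter in the definition of
$30B\cap\Omega_{k+1}$, and the maximal inequality gives
\begin{equation}\label{eq:small}
  |30B\cap\Omega_{k+1}|\le C\frac{\mu(31B)}{\lambda_{k+1}}\le\frac Cn|B|.
\end{equation}
Let $\cS$ be the family of maximal cubes of $\Omega_{k+1}$, in $\mathcal D^\alpha$, that meet $20B$. Each of them has
diameter at most $r$. Otherwise, by a) and b), it would contain a cube that meets $20B$, has diameter at most
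$r$ and has measure at least $c|B|$, contrary to \eqref{eq:small}. Hence the cubes of $\cS$ lie in $30B$, and by b)
and \eqref{eq:small},
\begin{equation}\label{eq:h1}
  \sum_{S\in\cS}(\diam S)^Q\le Cr^Q/n.
\end{equation}
By \eqref{eq:inside}, $20B\setminus\bigcup\cS\subseteq\Omega_{k-1}\setminus\Omega_{k+1}$. Thus the failure of
\eqref{eq:defect} gives
\begin{equation}\label{eq:h2}
  \mu\big(20B\setminus{\textstyle\bigcup}\cS\big)\le\mu(B)/n
\end{equation}
and, by the Cauchy-Schwarz inequality and \eqref{eq:crit},
\begin{equation}\label{eq:h3}
  \sum_{S\in\cS}\Big|\int_S(m,w)-\mu(S)\bar P_n\Big|\le\int_{30B}|P^\alpha_{k+1}-P^\alpha_{k-1}|\,d\mu
  \le\frac C{\sqrt n}\,\mu(B).
\end{equation}

Along a subsequence, $\bar P_n\to(\bar m,\bar w)$. We use in turn the $\e$-ellipticity of $B$, the monotonicity and
continuity of $\Phi$, and \eqref{eq:h2}-\eqref{eq:h3}, to get
$$\e\le\frac1{\mu(B)}\Phi\Big(\int_{10B}m,\int_{10B}w\Big)\le30^Q\,\Phi(\bar m,\bar w)+o(1).$$
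Hence $\bar m>0$ and $A:=\bar w/\bar m$ is positive definite.

Now let $Tz=z_0\circ\delta_{10r}z$, $U_n=\lambda_k^{-1}U^T$ and $\cS_n=\{T^{-1}S\mid S\in\cS\}$. Since $10r\le1$, we have
$\int_{B_3}|U_n|\le|B_3|$. As $\bar w-\bar mA=0$, the three conditions in \eqref{eq:rig} follow from
\eqref{eq:h1}, \eqref{eq:h2} and \eqref{eq:h3}. By Lemma \ref{l:rig}, $\mu(B)^{-1}\int_{10B}m\to0$. Since
$\mu(B)^{-1}\int_{10B}\tr w\le10^Q$, this contradicts the $\e$-ellipticity of $B$. The claim is proved.

\medskip\noindent{\bf Step III: choice of the level.}\\
By Vitali's covering lemma there are $\lambda_k$-critical and $\e$-elliptic balls $B^i$ such that the balls $30B^i$ are
disjoint and the balls $150B^i$ cover $E_{\lambda_k}$. By \eqref{eq:crit} and \eqref{eq:defect},
$$\lambda_k|E_{\lambda_k}|\le150^Q\sum_i\mu(B^i)\le\frac{150^Q}\eta\int e_k\,d\mu.$$
By \eqref{eq:budget}, the right-hand side is at most $\e$ for some $k\le k_0:=\lceil150^QC_2/(\eta\e)\rceil$. We take
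$M_\e=R^{k_0}\lambda_0$.
\end{proof}

\subsection{Step 4: iteration}
Fix $\e\in(0,1)$ such that $10^Q(d+5)C_1\e\le\frac12$, with $C_1$ from Lemma \ref{l:frame}. By \eqref{eq:inf}, the open
sets $\{N_A<(d+2)\e\}$ cover the compact set
$$\{(m,w)\mid m\ge0,\ w\ge0,\ m+\tr w\le1,\ \Phi(m,w)\le\e\}.$$
Choose a finite subcover, indexed by a set $\mathcal A$ of matrices containing $I$, and let
$K=\max_{A\in\mathcal A}K(A,\e)$.

Let $\|U\|_1\le1$ and let $\lambda\le M_\e$ be given by Proposition \ref{p:level}. Choose disjoint $\lambda$-critical balls
$B^i$ such that the balls $5B^i$ cover $\{|U|>\lambda\}$. We apply Lemma \ref{l:frame} to each $5B^i$. If $B^i$ is not
$\e$-elliptic then, since $N_A$ is linear, there is $A\in\mathcal A$ such that
$$\int_{10B^i}\big(N_A(m,w)+\e|U|\big)\le(d+3)\e\,\mu(10B^i)\le10^Q(d+3)\e\,\mu(B^i).$$
These terms add up to at most $10^Q(d+3)\e$. If $B^i$ is $\e$-elliptic we take $A=I$, and the same integral is at most
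$2\cdot10^Q\lambda|B^i|$. By Proposition \ref{p:level}, these terms add up to at most $2\cdot10^Q\e$.

Set $M=\max\{2,KM_\e\}$. For $\Lambda\ge M$ we have $\{\Phi(U)>\Lambda\}\subseteq\{|U|>\lambda\}$, and therefore
$$\int_{\{\Phi(U)>\Lambda\}}\Phi(U)\le10^Q(d+5)C_1\e\,\omega(\Lambda/M)\le\tfrac12\,\omega(\Lambda/M).$$
Since $M$ does not depend on $U$, this says that $\omega(\Lambda)\le\frac12\omega(\Lambda/M)$ for $\Lambda\ge M$. As
$\omega\le1$, we obtain $\omega(\Lambda)\le2\Lambda^{-\gamma}$ with $\gamma=\log2/\log M$. For $1<q<1+\gamma$ and $\|U\|_1\le1$,
$$\int_\GG\Phi(U)^q\le(q-1)\int_0^\infty\Lambda^{q-2}\omega(\Lambda)\,d\Lambda<\infty.$$
Theorem \ref{t:I} follows by homogeneity.\qed

\subsection{Proof of Lemma \ref{l:rig}}\label{s:rig}
We first recall some classical facts. Write $f*\Gamma(z)=\int f(\zeta)\Gamma(\zeta^{-1}\circ z)d\zeta$. The operator
$Y-A:D^2$ and its transpose are hypoelliptic by H\"ormander's theorem. By \cite{Fol}, Theor.~2.1 and Cor.~2.8, there is a
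function $\Gamma$, homogeneous of degree $2-Q$ and smooth away from the identity, such that
\begin{equation}\label{eq:rep}
  f=\big((Y-A:D^2)f\big)*\Gamma,\qquad f\in C_c^\infty(\GG).
\end{equation}
We have $(D_if)*\Gamma=f*\Gamma_i$ and $(D_iD_lf)*\Gamma=f*\Gamma_{il}$, where $\Gamma_i$ and $\Gamma_{il}$ are right-invariant
derivatives of $\Gamma$. They are homogeneous distributions of degree $1-Q$ and $-Q$, smooth away from the identity.
In particular $\Gamma,\Gamma_i\in L^s_{\rm loc}$ for some $s>1$.

The operator $\cT h:=\sum_{i,l}h_{il}*\Gamma_{il}$ is bounded on $L^2$ (\cite{Fol}, Prop.~1.9). By homogeneity and smoothness,
$$|\Gamma_{il}(\zeta^{-1}\circ z)-\Gamma_{il}(\zeta_0^{-1}\circ z)|\le C\frac{\varrho(\zeta,\zeta_0)}{\varrho(z,\zeta_0)^{Q+1}}
\qquad\text{if }\varrho(z,\zeta_0)\ge2\varrho(\zeta,\zeta_0).$$
Hence $\cT$ extends to a bounded operator from $L^1$ to weak $L^1$ (\cite{CW}, Chap.~III). Moreover, if $h$ has mean zero and is
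supported in the closure of $B(\zeta_0,r)$, then
\begin{equation}\label{eq:tail}
  \int_{\GG\setminus B(\zeta_0,Lr)}|\cT h|\le\frac CL\|h\|_{L^1},\qquad L\ge2.
\end{equation}

Let $h_n=\chi(w_n-m_nA)$ and let $\tilde j_n,\tilde g_n$ be the last two components of $(U_n)_\chi$. These functions are smooth,
supported in $B_2$ and bounded in $L^1$. Since
$(Y-A:D^2)(\chi m_n)=D^2:h_n+D\cdot\tilde j_n+\tilde g_n$, formula \eqref{eq:rep} gives
\begin{equation}\label{eq:split}
  \chi m_n=\cT h_n+R_n,\qquad R_n:=\sum_i\tilde j_{n,i}*\Gamma_i+\tilde g_n*\Gamma.
\end{equation}
By Minkowski's inequality, $R_n$ is bounded in $L^s(B_2)$.

The diameters of the sets in $\cS_n$ tend to zero uniformly. So \eqref{eq:rig} and uniform continuity imply that
\begin{equation}\label{eq:weak}
  \sum_{S\in\cS_n}\Big|\int_Sh_n\Big|\to0,\qquad\text{and}\qquad\int\varphi\,h_n\to0\quad\text{for every }\varphi\in C(\GG).
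\end{equation}
Write $h_n=h_n^0+\sum_{S\in\cS_n}h_{n,S}$, with $h_{n,S}=\big(h_n-|S|^{-1}\int_Sh_n\big)\one_S$. By \eqref{eq:rig} and \eqref{eq:weak},
$\|h_n^0\|_{L^1}\to0$, so $\cT h_n^0\to0$ in measure. Choose points $\zeta_S\in S$ and numbers $L_n\to\infty$ such that
$L_n^Q\sum_S(\diam S)^Q\to0$. The union of the balls $B(\zeta_S,L_n\diam S)$ has measure tending to zero. Outside this union,
$\sum_S|\cT h_{n,S}|$ has integral at most $C/L_n$ by \eqref{eq:tail}. We conclude that $\cT h_n\to0$ in measure.

By the first two conditions in \eqref{eq:rig}, also $\chi m_n\to0$ in measure. Then $R_n\to0$ in measure by \eqref{eq:split}. Being
bounded in $L^s(B_2)$, $R_n$ tends to zero in $L^1(B_2)$. Finally, the function
$\varphi(\zeta)=\int\chi(\zeta\circ z)\Gamma(z)dz$ is smooth, and since $m_n\ge0$,
$$\int_{B_1}m_n\le\int\chi^2m_n=\int h_n:D^2\varphi+\int\chi R_n\longrightarrow0$$
by \eqref{eq:weak}.\qed

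\section{Kinetic estimates: proof of Theorems \ref{t:K} and \ref{t:A}}\label{s:K}
From now on $\GG$ is the Galilean group, and we write $Z_t=(t,X_t,V_t)$.

\subsection{Proof of Theorem \ref{t:K}}
Let $p$ be the exponent conjugate to $q$ in Theorem \ref{t:I}. The process $\big(X_{Tt}/(TL),V_{Tt}/L\big)$ is again of the form
\eqref{eq:sde}, with diffusion matrix $Ta_{Tt}/L^2$. This substitution reduces \eqref{eq:K} to the case $T=L=1$. Define finite
measures on $\GG$ by
\begin{equation}\label{eq:occ}
  (m,w,j)(f)=\EE\int_0^\tau(1,a_t,-b_t)f(Z_t)\,dt,\qquad g(f)=\EE\left[f(Z_0)-f(Z_\tau)\right],
\end{equation}
and let $\nu(f)$ be the left-hand side of \eqref{eq:K}. By It\^o's formula, \eqref{eq:sys} holds in the sense of distributions.

Let $\psi_n\ge0$ be smooth compactly supported mollifiers on $\GG$. The convolution
$\psi_n*m(z)=\int\psi_n(z\circ\zeta^{-1})m(d\zeta)$ commutes with left-invariant vector fields. Hence $U_n=\psi_n*(m,w,j,g)$ is a
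system, and $\|U_n\|_1\le5$. Since $\Phi$ is concave and homogeneous of degree one, Jensen's inequality gives
$$\psi_n*\nu(z)=\EE\int_0^\tau\psi_n(z\circ Z_t^{-1})\,\Phi(1,a_t)\,dt\le\Phi(U_n(z)).$$
By Theorem \ref{t:I}, $\|\psi_n*\nu\|_{L^q}\le C$. Letting $n\to\infty$, we find that $\nu$ has a density whose $L^q$ norm is at most $C$.
H\"older's inequality yields \eqref{eq:K}.\qed

\subsection{Proof of Theorem \ref{t:A}}
Put $h=-Yu$ and $G=-\nabla_v^2u$. Let $\psi=(d+1)\Phi(h,G)$ where $h\ge0$ and $G\ge0$, and $\psi=0$ elsewhere. The function $\psi$ is
continuous in $\cO$. Since $h+a:G\le f$, the inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:amgm}
  \psi\le(\det a)^{-\frac1{d+1}}f\qquad\text{a.e. in }\cO.
\end{equation}
Fix $\e>0$. At each point of $\cO$ there is a positive definite matrix $A$ such that
\begin{equation}\label{eq:select}
  h+A:G<(\det A)^{\frac1{d+1}}\psi+\e(1+\tr A).
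\end{equation}
Indeed, if $h>0$ and $G>0$ we take $A=hG^{-1}$. If $h\le0$ we take a small multiple of $I$. If $\langle Ge,e\rangle\le0$ for a unit vector $e$,
we take $A=I+R\,e\otimes e$ with $R$ large. Condition \eqref{eq:select} is convex in $A$ and open with respect to the point. Hence a
partition of unity provides a smooth positive definite field $A$ satisfying it throughout $\cO$.

Let $Z$ solve \eqref{eq:sde} with $b=0$ and $\sigma_t=\sqrt{2A(Z_t)}$, starting from $z_0=(t_0,x_0,v_0)\in\cO$. Let $\tau_n$ be its exit times from
an increasing sequence of relatively compact open sets exhausting $\cO$. Since $|V|\le1$, we have
$\EE\int_{t_0}^{\tau_n}\tr A(Z_t)dt\le1$. By It\^o's formula, \eqref{eq:select} and Theorem \ref{t:K},
$$u(z_0)\le\EE[u(Z_{\tau_n})]+C\|\psi\|_{L^p(\cO)}+2\e.$$
As $V$ is a bounded martingale, $Z_t$ converges a.s., as $t\uparrow\sup_n\tau_n$, to a point $(t,x,v)\in\p\cO$ with $t>0$. If $|x|=1$ then
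$x\cdot v\ge0$, because $\frac d{dt}|X_t|^2=2X_t\cdot V_t$. So the limit belongs to $\p_k\cO$. We conclude by letting $n\to\infty$ and
$\e\to0$, and using \eqref{eq:amgm}.\qed

\section{The critical exponent: proof of Theorem \ref{t:low}}\label{s:low}
Theorem \ref{t:A} gives $p_*(d)<\infty$. By H\"older's inequality, $(\mathrm A_{p,\kappa})$ implies the same statement for all larger exponents.
So it remains to show that $(\mathrm A_{p,\kappa})$ fails, with a suitable $\kappa$, for every $p<4d+1$ and, when $d=1$, for some $p>6$. In this
section $p$ and $q$ denote arbitrary conjugate exponents in $(1,\infty)$.

\subsection{Step 1: duality}
\begin{lemma}\label{l:dual}
Assume $(\mathrm A_{p,\kappa})$. Let $m\ge0$, $w$ and $g$ be finite measures with compact support such that $Ym-\nabla_v^2:w=g$ and
$\kappa^{-1}mI\le w\le\kappa mI$. Then
$$\|m\|_{L^q}\le C\big(m(\GG)+|g|(\GG)\big),$$
with $C$ independent of $m,w,g$.
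\end{lemma}
\begin{proof}
Mollifying as in Section \ref{s:K}, we may assume that $m,w,g$ are smooth. We then add $\eta\varphi(1,I)$ to $(m,w)$, where
$0\le\varphi\in C_c^\infty$ equals one near the support of $m$, and $\eta>0$ is sent to zero at the end. In this way we may assume that $w=ma$,
where $a$ is smooth, satisfies \eqref{eq:ell} and equals $I$ outside a compact set.

Let $0\le f\in C_c^\infty$, $\beta=4(3+2d\kappa)$ and $u(z)=\EE\int_0^\infty e^{-\beta s}f(Z^z_s)ds$, where $Z^z$ is the space-time diffusion generated
by $\cL$ and started at $z$. Then $u$ is smooth, bounded and non-negative, and $\beta u-\cL u=f$. Suppose that $M=\sup u>0$. We claim that
$M\le C\|f\|_{L^p}$.

After a left translation we may assume that $u(0)\ge M/2$. The function $\psi=t+|x|^2+|v|^2$ satisfies $\psi\ge1$ on $\p_k\cO$, and $\psi\ge0$,
$\cL\psi\le\beta/4$ in $\cO$. Take a smooth convex function $G$ which vanishes on $(-\infty,M/4]$, with $0\le G'\le1$ and $G(M/2)\ge M/8$. Then
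$\tilde u=G(u-M\psi)$ vanishes on $\p_k\cO$. Since $u\ge M/4$ wherever $G'(u-M\psi)>0$, we have in $\cO$
$$\cL\tilde u\ge G'(u-M\psi)\,(\beta u-f-\beta M/4)\ge-f.$$
Thus $(\mathrm A_{p,\kappa})$ gives $M/8\le\tilde u(0)\le C\|f\|_{L^p}$, as claimed. The lemma now follows from the identity
$\int fm=\beta\int um+\int ug$.
\end{proof}

\subsection{Step 2: the bound $p_*(d)\ge4d+1$}
We construct processes that return close to $(x,v)=(0,0)$ along a deterministic Cantor set of times, of dimension close to $1/2$. In this step
$|\cdot|$ is the maximum norm on $\R^d$. We take $b=0$ and $\sigma_t$ diagonal, each diagonal entry being either $\e$ (\emph{slow} noise) or $1/\e$
(\emph{fast} noise). Then \eqref{eq:ell} holds with $\kappa=2/\e^2$. Fix $0<r\le\frac1{30d}$ and write
$K_\rho=\{(x,v)\mid|x|\le3\rho^3,\ |v|\le3\rho\}$.

\begin{lemma}\label{l:reset}
If $\e$ is small enough, depending on $r$, then for every starting point in $K_r$ there is a choice of $\sigma$ on $[0,r^2]$ such that, with
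probability at least $1-10dr$, we have $|V|<1$ on $[0,r^2]$ and $(X_{r^2},V_{r^2})\in K_{r^2}$.
\end{lemma}
\begin{proof}
The coordinates are treated separately, so let $d=1$. Let $(x,v)$ be the starting point and $v^*=-x/r^2$, so that $|v^*|\le3r$. We use fast
noise until $V$ hits $v^*$, and then slow noise until time $r^2-\e$. From that time we use fast noise until $V$ hits $0$, and then slow noise.

Each slow phase moves $V$ by less than $\sqrt\e$, except with probability at most $\e$. With fast noise, the mean exit time from $(-1,1)$ is at most
$\e^2$. So each fast phase reaches its target or $\pm1$ within time $\e$, except with probability at most $\e$. The probability of reaching $\pm1$ before the
target is at most $6r/(1-3r)$ in the first fast phase, and at most $3r+\sqrt\e$ in the second if the earlier phases have succeeded. For small $\e$ these
exceptional probabilities add up to less than $10r$. Outside the exceptional events, $|V_{r^2}|\le\sqrt\e$ and
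$|X_{r^2}|=|\int_0^{r^2}(V_t-v^*)dt|\le4\e+\sqrt\e$, which suffices for small $\e$.
\end{proof}

We call this procedure a \emph{reset}. Fix $\e$ as in the lemma, with $\e^2\le r$, and set $N=\lfloor\frac1{22dr}\rfloor$. We define recursively rules
$\Sigma_n$ for choosing $\sigma$ on $[0,1]$, for starting points in $K_r$. The rule $\Sigma_0$ always uses slow noise. The rule $\Sigma_{n+1}$ begins with $N$
rounds of duration $2r^2$. Each round consists of a reset followed by a copy of $\Sigma_n$ rescaled by $\delta_r$. The rescaled copy lasts a time $r^2$,
starts from $K_{r^2}$, and uses the same two values of the noise. The rounds are abandoned as soon as one of the following occurs:
\begin{itemize}
\item $|V|$ reaches $1$ during a reset, or a reset ends outside $K_{r^2}$;
\item $|V|$ reaches $2r$ during a copy of $\Sigma_n$.
\end{itemize}
Once the rounds are abandoned or completed, slow noise is used until time $1$.

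Let $\tau$ be the first time at which $|V|=2$. For every $n$, we have $|V|\le1$ until the final slow phase of $\Sigma_n$ begins. By Doob's inequality,
\begin{equation}\label{eq:escape}
  \PP(\tau\le1)\le d\e^2\le dr.
\end{equation}
A completed round ends in $K_r$, since then $|V|\le2r$ and $|X|\le3r^6+2r^3\le3r^3$. By Lemma \ref{l:reset} and \eqref{eq:escape}, each round is abandoned
with conditional probability at most $11dr$. Hence each of the $N$ copies of $\Sigma_n$ is started with probability at least $1/2$.

Define the deterministic sets
$$E_0=[0,1]\times\{|x|\le3,\ |v|\le2\},\qquad E_{n+1}=\bigcup_{i=1}^N\big((2i-1)r^2,0,0\big)\circ\delta_rE_n,$$
so that $|E_n|=(Nr^{4d+2})^n|E_0|$. Let $o_n$ be the infimum, over the starting points in $K_r$, of
$\EE\int_0^{\tau\wedge1}\one_{E_n}(Z_t)dt$ under $\Sigma_n$. Then $o_0\ge\frac12$ by \eqref{eq:escape}, and $o_{n+1}\ge\frac12Nr^2o_n$ by construction.

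Suppose that $(\mathrm A_{p,\kappa})$ holds. Lemma \ref{l:dual}, applied to the measures \eqref{eq:occ} for the stopping time $\tau\wedge1$, gives
$o_n\le C|E_n|^{1/p}$ with $C$ independent of $n$. Letting $n\to\infty$, we get
$$\tfrac12Nr^2\le(Nr^{4d+2})^{1/p}.$$
As $r\to0$, the left-hand side is of order $r$ and the right-hand side is of order $r^{(4d+1)/p}$. So if $p<4d+1$ and $r$ is small,
$(\mathrm A_{p,\kappa})$ fails for the corresponding $\kappa$.

\subsection{Step 3: amplification of a single perturbation}
From now on $d=1$. A \emph{perturbation} is a pair $(f,h)$ of real functions in $C_c^\infty(\R^3)$ such that $Yf=\p_v^2h$. Testing this equation against
the function $t$ shows that $\int f=0$. The class of perturbations is invariant under left translations and dilations.

\begin{lemma}\label{l:amp}
Let $(f,h)$ be a perturbation with $|f|,|h|\le\frac12$. Suppose that the convex function
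\begin{equation}\label{eq:I}
  I(\beta)=\int_{\R^3}\big((1+f)^{q-\beta}(1+h)^\beta-1\big),\qquad\beta\in\R,
\end{equation}
is not constant and attains a positive minimum. Then $(\mathrm A_{p,\kappa})$ fails for some $\kappa$.
\end{lemma}
\begin{proof}
The function $I$ is entire, and $I'$ changes sign at the minimum point $\beta_0$. As $\e\to0$, we have $\e^{-1}\im I(\beta+i\e)\to I'(\beta)$ locally
uniformly. By the intermediate value theorem there is $\zeta=\beta+i\e$ close to $\beta_0$, with $0<\e<1$, such that $I(\zeta)$ is real and positive. Put
$\kappa=e^{3\pi/(2\e)}$ and, for $m,w>0$,
$$H(m,w)=\re\big(m^{q-\zeta}w^\zeta\big)=m^{q-\beta}w^\beta\cos\big(\e\log\tfrac wm\big).$$
Consider the open cones
$$\cC_0=\big\{\e|\log\tfrac wm|<\tfrac\pi2\big\}\subseteq\cC=\big\{\kappa^{-1}<\tfrac wm<\kappa\big\}.$$
The function $H_0=H\one_{\cC_0}$ is continuous and non-negative, and $H_0\ge H$ on $\cC$.

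For $P=(m,w)\in\cC_0$ and $a=w/m$, the pair $U_P=(mf,wh)(t,x/\sqrt a,v/\sqrt a)$ is a perturbation. Since $\log3<\pi/\e$, the function $P+U_P$ takes values in $\cC$.
All the $U_P$ are supported in a fixed ball $B$. Since $I(\zeta)$ is real and positive,
\begin{equation}\label{eq:gain}
  \frac1{|B|}\int_BH(P+U_P)=\Big(1+\frac{aI(\zeta)}{|B|}\Big)H(P)\ge(1+\eta)H(P),\qquad\eta:=\frac{I(\zeta)}{\kappa|B|}.
\end{equation}

Suppose that $(\mathrm A_{p,\kappa})$ holds. For $P=(m,w)\in\cC$ let
$$F(P)=\sup\frac1{|B|}\int_B(m+\tilde f)^q,$$
where the supremum runs over the perturbations $(\tilde f,\tilde h)$ supported in $B$ such that $P+(\tilde f,\tilde h)$ takes values in $\cC$. Fix
$0\le\varphi\in C_c^\infty$ equal to one on $B$. Lemma \ref{l:dual}, applied to $\varphi P+(\tilde f,\tilde h)$, shows that $F(P)<\infty$: indeed, neither the mass
$m\int\varphi$ nor the source $mY\varphi-w\p_v^2\varphi$ depends on the perturbation. Also $F(P)\ge m^q$. Therefore
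$$c_0:=\inf_{\cC_0}F/H\in(0,\infty),\qquad F\ge c_0H_0\ \text{ on }\cC.$$

Fix $P\in\cC_0$ and $\eta'>0$. For each $z\in B$ choose a perturbation which comes within $\eta'$ of the supremum defining $F(P+U_P(z))$. Translate and dilate it into a
ball $B(z,\rho)\subseteq B$, and add it to $P+U_P$. By continuity, for all small $\rho$ the sum takes values in $\cC$, and the integral over $B(z,\rho)$ of the $q$-th power of its
first component is at least
$$\int_{B(z,\rho)}\big(c_0H_0(P+U_P)-2\eta'\big).$$
By Vitali's covering theorem, finitely many disjoint such balls cover $B$ up to a set of measure $\eta'$. Adding the corresponding perturbations to $U_P$ gives a competitor for
$F(P)$. Letting $\eta'\to0$ and using \eqref{eq:gain}, we obtain
$$F(P)\ge\frac{c_0}{|B|}\int_BH_0(P+U_P)\ge c_0(1+\eta)H(P),\qquad P\in\cC_0.$$
This contradicts the definition of $c_0$.
\end{proof}

\subsection{Step 4: the bound $p_*(1)>6$}
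It remains to find a perturbation satisfying the hypothesis of Lemma \ref{l:amp} for some $q<6/5$. We first construct a stationary solution, periodic in $x$. At $q=6/5$ and
$\beta=3/5$ its quadratic contribution to \eqref{eq:I} will vanish, and its cubic contribution will not.

\medskip\noindent{\bf Step I: a stationary wave.}\\
Let $y(\xi)=\mathrm{Ai}(2^{-2/3}\xi^2)$, where $\mathrm{Ai}$ is the Airy function. Then $y$ is a positive, even Schwartz function, and
\begin{equation}\label{eq:airy}
  \xi y''=y'+\xi^5y.
\end{equation}
Set
$$k=\xi^3y-\xi y',\qquad\hat m=2y+k,\qquad\hat w=3y-k.$$
From \eqref{eq:airy} we get $\hat m'=(\xi^3y)'-\xi^5y=\xi^2\hat w$. Write $y_n=\int_\R\xi^ny^2d\xi$. By parity and integration by parts, $\int yk=\frac12y_0$. Multiplying
\eqref{eq:airy} by $\xi y$ and integrating, we find $\int k^2=\int(\xi^6y^2+\xi^2y'^2)=\frac32y_0$. Therefore
\begin{equation}\label{eq:corr}
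  \int\hat m^2=\int\hat w^2=\frac{15}2y_0,\qquad\int\hat m\hat w=5y_0=\frac23\int\hat m^2.
\end{equation}
Multiplying \eqref{eq:airy} by $y'$ and integrating gives $\int y'^2=\frac53y_4$. Moreover, by parity and \eqref{eq:airy},
$$\int\hat m'^2=\int\big((\xi^3y)'\big)^2+y_{10}=9y_4-\int\xi^6yy''+y_{10}=\frac{23}2y_4.$$
Since $\hat w=5y-\hat m$, it follows that
\begin{equation}\label{eq:nonzero}
  \int\big(7\hat m'^2-6\hat m'\hat w'-3\hat w'^2\big)=\int\big(10\hat m'^2-75y'^2\big)=-10y_4\neq0.
\end{equation}

Let $\Psi(v)=(\Psi_1,\Psi_2)(v)=\int e^{iv\xi}(\hat m,\hat w)(\xi)d\xi$. The relation $\hat m'=\xi^2\hat w$ becomes $iv\Psi_1=\Psi_2''$. In particular
\begin{equation}\label{eq:second}
  \Psi_2''(0)=0,\qquad\Psi_1''(0)=-5\int\xi^2y\,d\xi<0.
\end{equation}
For every integer $n\ge1$, the pair $(f_n,h_n)=\re\big(e^{inx}\Psi(n^{1/3}v)\big)$ solves $Yf_n=\p_v^2h_n$.

\medskip\noindent{\bf Step II: a resonant triple.}\\
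For $n\ge3$ let $(f,h)=(f_1,h_1)+(f_n,h_n)+(f_{n+1},h_{n+1})$. Denote by $\langle\cdot\rangle$ the integral over $(x,v)\in[0,2\pi]\times\R$, divided by $2\pi$. By orthogonality,
Plancherel's theorem and \eqref{eq:corr},
\begin{equation}\label{eq:quad}
  \langle f\rangle=\langle h\rangle=0,\qquad\langle f^2\rangle=\langle h^2\rangle=:E>0,\qquad\langle fh\rangle=\tfrac23E.
\end{equation}
The cubic Taylor term of $(1+f)^{3/5}(1+h)^{3/5}$ is $\frac1{125}G(f,h)$, where
$$G(f,h)=7(f^3+h^3)-9fh(f+h).$$
We show that $\langle G(f,h)\rangle\ne0$ for large $n$. Let $\mathbf G$ be the symmetric complex trilinear form associated with $G$. The only resonance among the three frequencies is
$1+n=n+1$. After the substitution $u=n^{1/3}v$ and a Taylor expansion, we get
\begin{align*}
  \tfrac23n^{1/3}\langle G(f,h)\rangle
  &=\re\int\mathbf G\Big(\Psi(n^{-1/3}u),\,\Psi(u),\,\overline\Psi\big((1+\tfrac1n)^{1/3}u\big)\Big)du\\
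  &=\gamma_0+\gamma_1n^{-1/3}+\gamma_2n^{-2/3}+O(n^{-1}),
\end{align*}
where the $\gamma_i$ do not depend on $n$. By \eqref{eq:second},
$$\gamma_2=\frac12\re\int u^2\,\mathbf G\big(\Psi''(0),\Psi(u),\overline\Psi(u)\big)du
=\frac{\Psi_1''(0)}2\int u^2\big(7|\Psi_1|^2-6\re(\Psi_1\overline\Psi_2)-3|\Psi_2|^2\big)du.$$
This is non-zero by Plancherel's theorem and \eqref{eq:nonzero}. Hence, whatever the values of $\gamma_0$ and $\gamma_1$, we can fix $n$ such that $\langle G(f,h)\rangle\neq0$.

For small real $s$, consider
$$J(q,\beta)=\big\langle(1+sf)^{q-\beta}(1+sh)^\beta-1\big\rangle.$$
By Taylor's formula and \eqref{eq:quad}, uniformly for $|\ell|\le\frac12$,
$$J\big(\tfrac65,\tfrac35+\ell\big)=\frac E3s^2\ell^2+\frac{s^3}{125}\langle G(f,h)\rangle+O\big(|s|^3|\ell|+s^4\big).$$
By Young's inequality the error is at most $\frac E6s^2\ell^2+Cs^4$ in absolute value. Fix $s\ne0$ small, with the sign of $\langle G(f,h)\rangle$ and such that $|sf|,|sh|\le\frac14$.
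Then, for $q=6/5$,
\begin{equation}\label{eq:open}
  J(q,\cdot)>0\ \text{ on }\big[\tfrac1{10},\tfrac{11}{10}\big],\qquad
  J\big(q,\tfrac35\big)<\min\big\{J\big(q,\tfrac1{10}\big),J\big(q,\tfrac{11}{10}\big)\big\}.
\end{equation}
By continuity, \eqref{eq:open} also holds for some $q\in(1,6/5)$, which we now fix.

\medskip\noindent{\bf Step III: truncation.}\\
Since $[\p_v,Y]=\p_x$ commutes with $\p_v$ and $Y$, for all smooth $\varphi_1,\varphi_2$ the pair
$$\mathcal P(\varphi_1,\varphi_2):=\Big(\p_v^3\varphi_1+(Y^2\p_v^2+6Y\p_x\p_v+6\p_x^2)\varphi_2,\ \ (Y\p_v-2\p_x)\varphi_1+Y^3\varphi_2\Big)$$
solves the equation defining perturbations. (The stationary form of the identity for $\varphi_1$ is used in \cite{LMM}, Sect.~1.3.)

Let $\psi_1\in C_c^\infty(\R)$ be equal to $\frac i2\Psi_2(0)+i\Psi_2'(0)v$ near the origin. Since $\Psi_2''(0)=0$, there is a Schwartz function $\psi_2$ such that
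$$\Psi_2=iv\psi_1'-2i\psi_1-iv^3\psi_2.$$
The second component of $\mathcal P(e^{ix}\psi_1,e^{ix}\psi_2)$ is then $e^{ix}\Psi_2$, and the equation forces the first to be $e^{ix}\Psi_1$. By scaling and taking real parts,
$(f,h)=\mathcal P(\varphi_1,\varphi_2)$, where $\varphi_1,\varphi_2$ are real trigonometric polynomials in $x$ whose coefficients are Schwartz functions of $v$.

Let $\chi_R$ be a smooth function with values in $[0,1]$, equal to one on $[-R,R]^3$ and supported in $[-R-\sqrt R,R+\sqrt R]^3$, whose derivatives of positive order are $O(R^{-1/2})$.
Then $s\mathcal P(\chi_R\varphi_1,\chi_R\varphi_2)$ is a perturbation. It differs from $s\chi_R(f,h)$ by $O(R^{-1/2}(1+|v|)^{-2})$, so its components are bounded by $\frac12$ for large $R$.
The corresponding function $I=I_R$ in \eqref{eq:I} satisfies $I_R(\beta)/(2R)^2\to J(q,\beta)$, locally uniformly in $\beta$. Hence, for large $R$, the inequalities \eqref{eq:open} hold with
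$I_R$ in place of $J(q,\cdot)$. Being convex, $I_R$ then attains a positive minimum over $\R$, and it is not constant. By Lemma \ref{l:amp}, $(\mathrm A_{p,\kappa})$ fails for some $\kappa$,
with $p=q/(q-1)>6$. This completes the proof of Theorem \ref{t:low}.\qed

\end{document}
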